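# Exact Dynamic LIS: Square-Root Updates, Sublinear Range Queries, and a Polynomial Lower Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the exact length of a longest increasing subsequence (LIS) under insertions and deletions. We give a deterministic algorithm with Õ(√n) worst-case update time, improving the randomized Õ(n^{2/3}) bound of Kociumaka and Seddighin. We also give the first exact structure that supports both updates and subarray LIS queries in sublinear time. The range structure uses the block-and-fringe layout of Krizanc, Morin and Smid for range mode and range median.

Finally, we show that update time O(n^{1/5−ε}) would refute the OMv conjecture. Under that conjecture, this settles whether exact dynamic LIS admits subpolynomial update time.

## 1. Introduction

In *dynamic LIS*, an initially empty sequence undergoes insertions and deletions at arbitrary positions. Its length never exceeds a given bound n. After each update we must report the length of a longest strictly increasing subsequence. In *dynamic range LIS*, a query asks for this length in a given contiguous subarray.

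We use the word RAM, and Õ hides polylogarithmic factors.

### Previous results

Chen, Chu and Pinsker [CCP] achieved update time Õ(ℓ), where ℓ is the current LIS length and may be linear. The best bound in terms of n that we know of is the Monte Carlo O(n^{2/3} log⁴ n) algorithm of Kociumaka and Seddighin [KS]. In contrast, a (1+ε)-approximation can be maintained in polylogarithmic time [GJ1].

Gawrychowski and Janczewski [GJ2] studied this gap. They proved conditional lower bounds for two harder problems:

- n^{1/3−o(1)} for dynamic range LIS, under OMv;
- n^{1/2−o(1)} for weighted dynamic LIS, under the APSP hypothesis, which has since been refuted [AV].

They noted that no lower bound was known for dynamic LIS itself, beyond Ω(log n) comparisons. They also noted that the exact algorithm of [KS] does not support range queries.

### New results

**Theorem 1.** Dynamic LIS has a deterministic algorithm with Õ(√n) worst-case update time and O(n^{3/2}) space.

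**Theorem 2.** Dynamic range LIS has a deterministic algorithm with Õ(n^{3/4}) worst-case update and query time and O(n^{7/4}) space.

In the *OMv problem* we are given an m×m Boolean matrix M and then m Boolean vectors, one at a time. Each Boolean matrix-vector product must be output before the next vector arrives. The OMv conjecture [HKNS] states that no bounded-error algorithm does this in total time O(m^{3−ε}) for any ε>0.

**Theorem 3.** If dynamic LIS has amortized update time O(n^α), then OMv can be solved in time Õ(m^{(8+5α)/3}). Hence the OMv conjecture rules out α<1/5. This includes Monte Carlo algorithms that work only against an oblivious adversary.

In particular, subpolynomial update time would solve OMv in time m^{8/3+o(1)}.

| Problem | Previous bound | This paper |
|---|---|---|
| Dynamic LIS, upper bound | Õ(n^{2/3}), randomized | Õ(n^{1/2}), deterministic |
| Dynamic LIS, lower bound | Ω(log n) comparisons | n^{1/5−o(1)} under OMv |
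| Dynamic range LIS, upper bound | no sublinear bound | Õ(n^{3/4}), deterministic |

The upper and lower exponents do not match, and we do not determine the optimal ones.

### The idea

Krizanc, Morin and Smid [KMS] cut a list into blocks and store an answer for every stretch between two block boundaries. A query range consists of such a stretch and a short fringe. Their key observation is that the stored answer is *stable*: a fringe of f elements creates only O(f) candidates for the mode, and moves the median by only O(f) ranks. Counting queries then identify the answer.

Theorem 2 uses their block-and-fringe layout. Both of our algorithms store the set of pile tops in patience sorting, which is similarly stable. It can have linear size, but one extra element changes it in only O(1) places. We attach a certificate to each block that lets us find these changes by counting queries, in polylogarithmic time per block. For comparison, the static method of [DD] recomputes the whole set, in Õ(ℓ) time per block.

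The certificate can also be repaired in polylogarithmic time when the block itself changes. This is what makes Theorem 2 possible.

Theorem 3 has a separate proof, in Section 6.

## 2. Preliminaries

Write [a..b] for an integer interval and 1[·] for an indicator. We use two published results.

**List labelling [W].** An ordered list of at most n items can be stored in order in an array of O(n) slots. Each insertion or deletion takes O(log² n) deterministic worst-case time, and so moves O(log² n) items.

Apply this once to the order by position and once to the order by value. Equal values are ordered by decreasing position, which preserves strictly increasing subsequences. Balanced search trees locate the items.

At polylogarithmic overhead, we may therefore assume the following model. There are N=O(n) slots, where N is a fourth power. Each slot is empty or holds a value in [1..N], and the stored values are distinct. An update fills or empties one slot. To simulate an original update, remove all relabelled items and then reinsert them.

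For a sequence B, let L_B(x,y) be the LIS length of its elements with values in (x,y]. It is 0 if x≥y. Let n_B(x) be the number of its values that are at most x.

**Static range LIS** ([T]; see also [GGK, Section 5]). A permutation of length b can be preprocessed deterministically in O(b log² b) time so that the LIS length of any subarray is returned in O(log b) time.

Exchanging positions and values preserves increasing subsequences. So in Õ(|B|) time we can build an *oracle for B* that evaluates L_B and n_B in O(log N) time.

We store arrays indexed by [0..N], and subsets of [1..N], in segment trees whose nodes are allocated on demand. They support interval addition, assignment, sum and minimum in O(log N) worst-case time, using O(N) space.

Define

Tails(X) = { y∈[1..N] : L_X(0,y) > L_X(0,y−1) }.

This is a subset of the values of X, and it has exactly L_X(0,y) elements in [1..y]. Its size is the LIS length of X. The *patience-sorting rule* says that appending p to X adds p to this set and removes the smallest element larger than p, if there is one.

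Splitting an increasing subsequence of a concatenation XB gives

$$L_{XB}(0,y)=\max_{0\le x\le y}\bigl(L_X(0,x)+L_B(x,y)\bigr).\tag{1}$$

## 3. The structure of one block

A *height sequence from x to y* for b₁,…,b_r is an integer sequence x=h₀≤h₁≤…≤h_r=y. It *collects* b_i if h_{i−1}<b_i≤h_i.

The collected elements form an increasing subsequence with values in (x,y]. Conversely, every such subsequence is among the elements collected by some height sequence.

The indicator that b_i is collected equals 1[h_i≥b_i]−1[h_{i−1}≥b_i]. Thus, if score(h) counts the collected elements from any fixed subset, then

$$\operatorname{score}(h\wedge h')+\operatorname{score}(h\vee h')=\operatorname{score}(h)+\operatorname{score}(h'),\tag{2}$$

where ∧ and ∨ are the coordinatewise minimum and maximum.

The first lemma is a form of Tiskin's unit-Monge property.

**Lemma 4.** Each value v of B has a *deadline* d(v)∈[0..v−1] such that

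L_B(x,y) = #{ v∈B : d(v) ≤ x < v ≤ y }.

*Proof.* Let x≤x′<v. Apply (2) to optimal height sequences from x to v and from x′ to v−1. This gives

L_B(x,v)−L_B(x,v−1) ≤ L_B(x′,v)−L_B(x′,v−1).

So this difference, which is 0 or 1, is nondecreasing in x∈[0..v−1]. It vanishes if v∉B, and it equals 1 at x=v−1 if v∈B. Let d(v) be the first x at which it equals 1, and sum over v∈(x,y]. ∎

Call a function F:[0..N]²→{0,1} *monotone* if it is nondecreasing in both arguments. One insertion may change many deadlines, but its effect on L_B is simple.

**Lemma 5.** Let B⁺ be obtained by inserting p into B. Let B′ be B without the elements that follow the insertion position and are smaller than p. Then

L_{B⁺} − L_B = U − V

for monotone functions U and V. Each can be evaluated with O(1) calls to oracles for B, B⁺ and B′.

*Proof.* Let p have index q in B⁺. Consider height sequences for B⁺, and let the score count collected elements other than p. For x≤y, the optimal score from x to y is L_B(x,y). The difference Δ=L_{B⁺}−L_B is 1 if some optimal sequence collects p, and 0 otherwise.

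Set U(x,y)=1 if some optimal sequence has h_q≥p, and U(x,y)=0 otherwise. Then Δ≤U. Put V=U−Δ.

Suppose x≤x′, y≤y′ and x′≤y′. Let h and h′ be optimal for (x,y) and (x′,y′). By (2), h∧h′ is optimal for (x,y) and h∨h′ is optimal for (x′,y′).

If h_q≥p, then (h∨h′)_q≥p. So U is monotone. If in addition h′ collects p, then h∧h′ collects p. Thus U(x,y)=1 and Δ(x′,y′)=1 imply Δ(x,y)=1, so V is monotone as well.

Next we show that

U(x,y)=1 if and only if y≥p and L_{B′}(x,y)=L_B(x,y).

If h_q≥p, then y≥p and all scored elements lie in B′. Conversely, take a height sequence that collects an optimal subsequence of B′, and replace h_i by max(h_i,p) for all i≥q. It keeps its endpoints and still collects that subsequence. This proves the equivalence, so U and V can be evaluated.

For x>y, set U(x,y)=U(y,y) and V(x,y)=V(y,y). This preserves monotonicity, and U−V=0 there, as required. ∎

## 4. Links

A *link* consists of a block B and an *input set* T⊆[1..N] disjoint from the values of B. Its *output* is the set R satisfying

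$$|R\cap[1..y]|=\max_{0\le x\le y}\bigl(|T\cap[1..x]|+L_B(x,y)\bigr)\quad\text{for all }y.\tag{3}$$

Lemma 7 below constructs R. By (1), if T=Tails(X) then R=Tails(XB).

**Proposition 6.** Given an oracle for B, a link and its output can be maintained in O(N) space under the following operations, each in polylogarithmic worst-case time.

- **(a)** Insert or delete one element of T. At most one element enters or leaves R.
- **(b)** Insert or delete one element of B, given the three oracles of Lemma 5. At most seven elements enter or leave R.

The rest of this section proves the proposition.

### 4.1 The certificate

Associate with the link the points (d(v),v) for v∈B and (t,t) for t∈T. Call the two coordinates the *deadline* and the *key*. All keys are distinct.

Let C(x,y) count the points with deadline at most x and key at most y. By Lemma 4, with w=min(x,y),

$$C(x,y)=|T\cap[1..w]|+n_B(w)+L_B(x,y).\tag{4}$$

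So C can be evaluated in O(log N) time without storing the points.

A *threshold function* is a nondecreasing map θ:[0..N]→[0..N], with the convention θ(N+1)=N. A point (d,v) is *low* if v≤θ(d), and *high* otherwise. Let P(x) count the low points with deadline at most x. All counts are zero at x=−1.

Given a *capacity function* c:[0..N]→ℤ, the *slack* at x is c(x)−P(x). Call x *tight* if its slack is zero, and a *jump* if θ(x)<θ(x+1). We say that θ is **valid for c** if all slacks are nonnegative and every jump is tight.

This certifies the greedy solution to the classical problem of scheduling unit jobs with deadlines, and Lemma 8 implements the usual exchange steps for that problem. We prove everything we need directly.

Let u(y) be the largest x∈[0..N] with θ(x)<y, or −1 if there is none. The function u is nondecreasing and can be evaluated by binary search. A point with key y is high exactly when its deadline is at most u(y).

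**Lemma 7.** If θ is valid for c=n_B, then the set R of keys of high points satisfies (3).

*Proof.* Fix y and let ρ=|R∩[1..y]|. For every x∈[0..N],

C(x,y) ≤ P(x)+ρ ≤ n_B(x)+ρ.

We claim that equality holds for some x. If u(y)=−1, then ρ=0 and x=0 works.

Otherwise take x=u(y). This is a jump, so it is tight. Every low point with deadline at most x has key below y. Every high point with key at most y has deadline at most x. Hence C(x,y)=P(x)+ρ=n_B(x)+ρ.

Therefore ρ=max_x (C(x,y)−n_B(x)). By (4), no x>y does better than x=y, and for x≤y the expression is the one in (3). ∎

A link stores T, R, θ, P and the slack array. Between operations, θ is valid for n_B. Initially B and T are empty and θ≡N.

We can count the low points with deadline at most x and key at most y. With w=min(x,u(y)), their number is

$$P(w)+C(x,y)-C(w,y).\tag{5}$$

Indeed, low points with deadline at most w have key below y, and points with deadline in (w,x] and key at most y are low. Subtracting (5) from C(x,y) counts the high points.

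Binary search on these counts finds, in polylogarithmic time, the low point of largest key or the high point of smallest key in any interval of deadlines. Once its key v is known, its deadline is the first x with C(x,v)−C(x,v−1)=1.

### 4.2 Changing the capacity

**Lemma 8.** Suppose θ is valid for c. Let c′(x)=c(x)±1[x≥z], where z∈[0..N] and c′≥0. In polylogarithmic time we can make θ valid for c′. At most one point changes between low and high.

*Proof.* **Decrease.** If no x≥z is tight, then θ remains valid. Otherwise let e be the first tight index that is at least z. Since c′(e)≥0, we have P(e)=c(e)≥1.

Let (d,v) be the low point of largest key with d≤e. Set

θ′(x)=min(θ(x),v−1) for x≤e,

and leave the other thresholds unchanged. Then θ′ is nondecreasing, and only (d,v) changes status.

The slack changes by 1[x≥d]−1[x≥z]. It decreases only when z≤x<d. It was positive there, by the choice of e.

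Let x be a jump of θ′. We check that x is tight.

- If x≥e, its slack is unchanged, and x is either e or an old jump.
- If x<e, it is an old jump, so it was tight and x<z. Also θ(x)<v−1<θ(d), so x<d. Its slack is again unchanged.

**Increase.** Let e be the last tight index below z, or −1 if there is none. If no high point has deadline above e, set θ′(x)=N for all x>e. No point changes status. Every remaining jump is e or an old jump below e, and so is still tight.

Otherwise let (d,v) be the high point of smallest key with d>e. Set

θ′(x)=max(θ(x),v) for x>e.

Again θ′ is nondecreasing, and only (d,v) changes status.

The slack changes by 1[x≥z]−1[x≥d]. It decreases only when d≤x<z. It was positive there, by the choice of e.

Let x be a jump of θ′.

- If x≤e, its slack is unchanged, and x is either e or an old jump.
- If x>e, it is an old jump, so it was tight and x≥z. Also θ(x+1)>v>θ(d), so x≥d. Its slack is again unchanged.

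**Running time.** We find e by interval-minimum queries on the slack, and (d,v) by (5). Since θ is nondecreasing, its change is one interval assignment. Updating P and the slack takes O(1) interval additions. ∎

### 4.3 Proof of Proposition 6

Both operations have two steps.

1. Change the point set while keeping θ fixed. Update P and R, but leave the slack array unchanged. Then θ is valid for the temporary capacity c̃ = c + P_new − P_old.
2. Use Lemma 8 to move from c̃ to the correct capacity.

**(a)** The point (t,t) appears or disappears. If it is high, then t enters or leaves R and nothing else changes. If it is low, then P changes by ±1[x≥t], and one application of Lemma 8 restores the capacity.

**(b)** Let p be the inserted or deleted value. By (4) and Lemma 5,

C_new − C_old = ±(U − V + W), where W(x,y)=1[min(x,y)≥p].

The functions U, V and W are monotone. Extend them by zero to x=−1. For either point set,

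$$P(x)-P(x-1)=C(x,\theta(x))-C(x-1,\theta(x)),\tag{6}$$

$$1[y\in R]=C(u(y),y)-C(u(y),y-1).\tag{7}$$

Fix F∈{U,V,W}. Since θ is nondecreasing, so is the 0/1 sequence

F(−1,θ(0)), F(0,θ(0)), F(0,θ(1)), F(1,θ(1)), …, F(N,θ(N)).

Thus F contributes to the change in (6) for at most one x, which binary search finds. Likewise, the sequence

F(u(1),0), F(u(1),1), F(u(2),1), F(u(2),2), …, F(u(N),N)

is nondecreasing. Thus F contributes to the change in (7) for at most one y, again found by binary search.

So Step 1 changes R in at most three elements, and changes P by at most three terms of the form ±1[x≥z].

The function n_B changes by ±1[x≥p]. The correct capacity therefore differs from c̃ by at most four such terms. Apply Lemma 8 to the positive terms first and then to the negative ones. All intermediate capacities are nonnegative, because the first and last are. This changes at most four more elements of R. ∎

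## 5. The algorithms

A *chain* is a list of links on consecutive blocks of slots. The first input is empty, and each later input is the previous output. By (1) and (3), each output is the tail set of the sequence from the start of the chain to the end of that link's block.

Suppose one block changes and the oracles of Lemma 5 are available. Apply Proposition 6(b) to its link. Then pass each of the at most seven output changes down the chain using Proposition 6(a). Each causes at most one change in every later link.

A chain of b links is therefore updated in Õ(b) time. The disjointness condition holds throughout, because an input contains only values from earlier slots.

**Proof of Theorem 1.** Use one chain with √N blocks of √N slots each. An update builds the oracles for one block in Õ(√N) time and updates the chain in Õ(√N) time. The answer is the size of the last output. The links use O(N^{3/2}) space. ∎

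**Proof of Theorem 2.** Divide the slots into *large blocks* of N^{3/4} slots. Subdivide these into *small blocks* of N^{1/2} slots. The first slot of each small block is a *checkpoint*.

Keep one chain for every checkpoint. It uses small blocks until the end of the checkpoint's large block, and large blocks from then on. There are N^{1/2} chains, each with at most 2N^{1/4} links, so the space is O(N^{7/4}). Each block's oracle is shared by all links on that block.

*Update.* Build the oracles for the affected small block and large block once, in Õ(N^{3/4}) time. Each chain has at most one link whose block changes. Updating all chains takes Õ(N^{1/2}·N^{1/4}) time.

*Query on slots [i..j].* If the range contains no complete small block, it has O(√N) slots and we use patience sorting. Otherwise let γ be the first checkpoint at or after i, and proceed as follows.

1. Compute the tail set of the left fringe [i..γ−1]. It has fewer than √N elements.
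2. Insert these elements one at a time into the first input of γ's chain, propagating each change. This takes Õ(N^{1/2}·N^{1/4}) time.
3. Take the last link whose block ends at some slot j′≤j. Its output is now the tail set of [i..j′].
4. Apply the patience-sorting rule to this set for the fewer than N^{3/4} slots in [j′+1..j]. Report the size of the result.
5. Undo all memory writes made by the query.

The total time is Õ(N^{3/4}). ∎

## 6. The lower bound

Notation in this section is independent of Sections 3–5.

We use grids with linearly varying edge costs, following Abboud and Dahlgaard [AD], and turn grids into point sets, following [GJ2]. Those reductions select a matrix row with a query or a large weight change. Here an update changes one weight by only one, so selecting a row is expensive.

To overcome this, we arrange the rows as lines. Setting a slope costs O(k²) updates, but it serves k² parallel lines. Each line then tests k matrix entries at once.

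### 6.1 From grids to sequences

Consider the directed grid on [0..Z]² with *east* edges (i,j)→(i+1,j) and *north* edges (i,j)→(i,j+1). All paths run from (0,0) to (Z,Z).

**Lemma 9.** A grid with edge weights in [0..K] can be represented by a sequence of length O(Z²K) whose LIS length is the maximum weight of a path. Changing a weight by one corresponds to one insertion or deletion, computable in O(log(ZK)) time.

*Proof.* Let δ=1/(4Z+4). Map the edges leaving (i,j) to points as follows:

- the east edge goes to (i+½−δj, j+δi);
- the north edge goes to (i+δj, j+½−δi).

Consider the east edge e leaving (i,j) and another edge f leaving (i′,j′). Then e precedes f on some path exactly when i′>i and j′≥j. We claim that this holds exactly when f's point is larger in both coordinates.

If f is north, its first coordinate is larger iff i′>i, and its second is larger iff j′≥j.

If f is east, its first coordinate is larger iff either i′>i, or i′=i and j′<j. Its second is larger iff either j′>j, or j′=j and i′>i. Both hold exactly when i′>i and j′≥j.

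The case where e is north is symmetric. So increasing point sets correspond exactly to subsets of paths.

In each coordinate, the points have distinct values that are multiples of δ. Replace the point of an edge of weight w by w copies, shifted by (tη,tη) for t=1,…,w, where η=δ/(K+1). List the second coordinates in order of the first. The copies of one edge form an increasing sequence, and comparisons between different edges are unchanged. A balanced search tree gives the position of a copy to be inserted or deleted. ∎

### 6.2 Testing a line

Fix k≥1. A *line* is a pair (a,s) with 0≤a<k² and 0≤s<k. For each g∈[0..k−1], it passes through the *site*

(g, a+(2g+1)s).

Fix arbitrary bits μ(a,s,g). A changing set of sites is *marked*. Call the line (a,s) **blocked** if, for some g, its g-th site is marked and μ(a,s,g)=1.

**Lemma 10.** There is a dynamic LIS instance of length O(k⁵), depending on μ, with the following property. Given any new set of marks, O(k³) updates suffice to determine which lines are blocked. The updates do not depend on the reported answers.

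*Proof.* We first define edge costs that test one selected line (a,s). Put σ=2s+1 and Z=6k².

The vertex (i,j) has *time* i+j and *height* j. An edge has the time of its head. Every path uses one edge of each time 1,…,2Z, and exactly Z north edges.

The first 2k² times form the *prologue*, and the last Z times form the *epilogue*. The 4k² times in between form k *stages*, numbered g=0,…,k−1. Each stage has two *periods*, and each period has *steps* r=1,…,2k.

**Base costs.**

- East edges cost 0.
- A north edge at step r of a period costs 2r.
- North edges in column 0 during the prologue, or in column Z during the epilogue, cost 2σ.
- All other north edges in the prologue and epilogue cost 4k.

**Adjustments.** A cost on a vertex is added to each of its incoming edges.

1. Every east edge leaving column 0 costs one more, except the edge at height 2a.
2. A vertex at the end of stage g costs 1 if its height is not congruent to g+1 modulo 2.
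3. The vertex of height g+2z at the end of the first period of stage g costs 1 if the site (g,z) is marked.
4. For every triple with μ(a′,s′,g)=1, consider step 2s′+1 of the first period of stage g. Add 1 to the north edge at that step that leaves height 2a′+g(4s′+1)+2s′. Subtract 1 from the north edge immediately following it.

Distinct triples in item 4 affect distinct edges.

**Normalization.** For the analysis, subtract 2σ from every north edge. Also, at every step r<σ of every period, add 2(σ−r) to all edges. This lowers the cost of every path by the same amount,

D_s = 2σZ − 2kσ(σ−1).

Call an edge *deviant* if it is one of the following:

- an east edge at a step r<σ;
- a north edge at a step r>σ;
- a north edge of base cost 4k in the prologue or epilogue.

After normalization, deviant edges have base cost at least 2. All other edges have base cost 0.

**Claim.** Every path has nonnegative normalized cost. A path of normalized cost zero exists if and only if (a,s) is not blocked.

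The only negative terms are the discounts in item 4. Group the steps of each first period into pairs (2s′+1, 2s′+2). A path receives at most one discount per pair. So a pair in which it uses a deviant edge costs at least 1.

If the path uses no deviant edge in a pair, it cannot go east and then north there. Any discount it receives is then cancelled by the matching surcharge on the preceding edge. Hence every path has nonnegative cost. Moreover, a zero-cost path has no deviant edge and pays nothing under items 1–3.

Such a path leaves column 0 at height 2a and stays at that height until the prologue ends. In each period it goes north at steps 1,…,2s, has a free choice at step σ, and then goes east. It therefore rises by 4s, 4s+1 or 4s+2 in each stage. By induction, item 2 forces a rise of exactly 4s+1.

So the path starts stage g at height 2a+g(4s+1), and it goes north at exactly one of the two free steps of that stage.

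- **North at the first free step.** The path pays μ(a,s,g) under item 4. It receives no matching discount, since its next edge is east. Its height in the middle of the stage has the parity of g+1, so it pays for no mark.
- **North at the second free step.** All its adjustments under item 4 cancel. Its height in the middle of the stage is g+2(a+(2g+1)s). It pays 1 exactly when the line's g-th site is marked.

Thus stage g can be crossed at zero cost unless μ(a,s,g)=1 and the g-th site is marked. The choices in different stages are independent. The epilogue can always be crossed at zero cost, by going east to column Z and then north. This proves the claim.

**The LIS instance.** The actual, unnormalized edge costs lie in [0..K] for K=4k+3. Give each edge the weight K minus its cost, and apply Lemma 9. The sequence has length O(k⁵). By the claim, its LIS length equals 2ZK−D_s exactly when (a,s) is not blocked.

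It remains to count updates.

- Replacing the marks takes O(k³) updates, since there are O(k³) sites.
- Changing a takes two updates.
- Changing s by one alters O(k²) edge costs by two each.

Loop over s, and for each s loop over all a. This tests every line with O(k³) updates in total, including the cost of resetting s to zero. ∎

### 6.3 Proof of Theorem 3

We cover the matrix by shifted copies of the incidence pattern of lines and sites. This is similar in spirit to the filtering reductions of [AASW].

Pad M so that m=k³. Index its rows by lines (a,s). Index its columns by pairs (g,z) with 0≤g<k and z∈ℤ/k²ℤ.

For each shift t∈ℤ/k²ℤ, build an instance of Lemma 10 with

μ_t(a,s,g) = M[(a,s), (g, a+(2g+1)s+t)].

When a vector v arrives, mark the site (g,z) in instance t exactly when v[(g,z+t)]=1.

For fixed a, s and g, the value a+(2g+1)s+t runs through every residue modulo k² as t varies. Hence (Mv)[(a,s)]=1 if and only if the line (a,s) is blocked in some instance. Lemma 10 therefore computes Mv before the next vector is needed.

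Building the k² instances from empty sequences takes O(k⁷) insertions. Each of the k³ vectors takes O(k²·k³) updates. In total there are O(k⁸) updates on sequences of length O(k⁵), so the running time is

Õ(k^{8+5α}) = Õ(m^{(8+5α)/3}).

The updates do not depend on the algorithm's answers. For a Monte Carlo algorithm, run O(log m) independent copies and take majorities. All answers are then correct with high probability. ∎

**Remark.** Polynomial preprocessing of the initial sequence does not help. Take k=⌈m^β⌉ for a small constant β>0, and apply the reduction to each k³×k³ tile of M. Preprocessing costs m²k^{O(1)}, and the updates cost Õ(m³/k^{1−5α}). Both are truly subcubic when α<1/5 and β is small enough.
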